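\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\df}{\mathop{\mathrm{def}}\nolimits}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\begin{document}
\title{Why the Capacities of Pauli Channels\\ Cannot Be Computed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper takes up four questions.
(1)~Can the capacities of a Pauli channel be computed?
(2)~Where does the difficulty come from?
(3)~How can Pauli noise express it?
(4)~Which challenges remain?
The answer to the first is no. No algorithm approximates the quantum capacity,
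or the private capacity, of multi-qubit Pauli channels with rational error
probabilities to within any fixed additive error. The same is true of the
one-way distillable entanglement and the one-way secret key rate of
Bell-diagonal states. This strengthens Xiao's recent theorem on the quantum
capacity of unrestricted channels.
\end{abstract}

\section{Organization of this paper}

Section~\ref{S:intro}: The problem, earlier work and the results.

Section~\ref{S:hard}: The hard entropy problem, and how the results follow
from it.

Section~\ref{S:proof}: Turning that problem into a Pauli channel.

Section~\ref{S:open}: Open challenges.

\section{Introduction}
\label{S:intro}

[N.B. The reduction starts from a hardness result of Xiao, quoted as
Proposition~\ref{P:xiao}. The new work is Theorem~\ref{T:real} and its
consequences. Entropies are in nats.]

Among the major challenges of quantum information processing, Lo \cite{lo}
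listed in 2003 the search for an efficient method of computing quantum channel
capacities. I will show that, even for Pauli noise, there is no method at all.
Three questions come first:

(1) What is the problem?

(2) Why do Pauli channels need their own answer?

(3) What can be proved?

\subsection{What is the problem?}

Send a state $\rho$ through $n$ uses of a channel $\cN$. Let $B$ be the output,
held by Bob, and let $E$ be the environment, held by Eve. The coherent
information is $I_c(\rho)=S(B)-S(E)$. The quantum and private capacities are
\cite{devetak,cwy}
\begin{equation}
\begin{split}
Q(\cN)&=\sup_n\frac1n\max_\rho I_c(\rho),\\
P(\cN)&=\sup_n\frac1n\max_{\{q_u,\rho_u\}}
\Big[I_c\Big(\sum_u q_u\rho_u\Big)-\sum_u q_uI_c(\rho_u)\Big].
\end{split}
\label{E:cap}
\end{equation}
They satisfy $Q\le P$. Each maximum can be computed. The trouble is the supremum
over $n$.

Cubitt et al.\ \cite{cubitt} showed that no fixed $n$ detects positive quantum
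capacity for all channels. Bhattacharyya, Mehta and Zhao \cite{bmz} showed that
estimating $Q$ is QMA-hard for channels given by circuits. Xiao \cite{xiao} has
now proved that $Q$ is uncomputable when the input is an arbitrary Choi matrix.
His starting point is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ \cite{mip}, in
the form developed for the Aldous--Lyons conjecture \cite{bclv,bcv}.

\subsection{Why do Pauli channels need their own answer?}

A {\it Pauli channel} on $m$ qubits is a map
\[
\cP(\rho)=\sum_{\sigma\in\{I,X,Y,Z\}^{\otimes m}}p(\sigma)\,\sigma\rho\sigma .
\]
It is specified by one classical probability distribution. Errors may be
correlated within one use, and different uses are independent.

\subsubsection*{1.~They are the standard model of noise.}
Stabilizer codes are designed against Pauli noise. The associated Bell-diagonal
states are the usual setting for entanglement distillation \cite{bdsw} and for
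security proofs of quantum key distribution.

\subsubsection*{2.~They might have been a tractable case.}
The hashing rate $m\ln2-S(p)$ is achievable \cite{bdsw}, so all that has to be
found is the extra gain from degenerate codes \cite{dss}. At low noise a
single-letter formula for $Q$ has recently been obtained \cite{low}.

\subsubsection*{3.~The known construction is far from Pauli.}
Xiao's channel reads a letter that obeys nonlinear constraints, and prepares
non-stabilizer states that depend on it. A Pauli channel can do neither. It
prepares no such states, and it treats every Pauli shift of its input alike.

\subsection{What can be proved?}

\begin{theorem}\label{T:main}
Fix any constant $C$. No algorithm, given a Pauli channel $\cP$ with rational
probabilities, always outputs a number within $C$ of $Q(\cP)$. The same holds
for $P(\cP)$. The number of qubits is part of the input.
\end{theorem}

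The proof is a reduction from a class of entropy problems with classical inputs.
For $v\in\F^k$, let $\psi_v$ be the {\it sign state}, the projector onto
\[
k^{-1/2}\sum_{b=1}^k(-1)^{v_b}|b\rangle .
\]
A {\it sign system} $\Sigma$ consists of finite sets $\cA$ and $\Omega$, maps
$v:\cA\times\Omega\to\F^k$ and $w:\cA\times\Omega\to\F^{k'}$, and a computable
real cost $c(a)$ for each letter $a\in\cA$. With $\omega$ uniform in $\Omega$,
put $\xi_a=\E_\omega\psi_{v(a,\omega)}$ and $\zeta_a=\E_\omega\psi_{w(a,\omega)}$.
The {\it value} of the system is
\begin{equation}
F(\Sigma)=\sup_n\frac1n\max\Big[S\Big(\E\bigotimes_{i}\xi_{a_i}\Big)
-S\Big(\E\bigotimes_i\zeta_{a_i}\Big)-\E\sum_ic(a_i)\Big],
\label{E:F}
\end{equation}
where the maximum is over all joint laws of $(a_1,\dots,a_n)$.

\begin{theorem}\label{T:real}
Given a sign system $\Sigma$ and a rational $\epsilon>0$, one can compute a Pauli
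channel $\cP$ with rational probabilities and a rational number $b$ such that
\[
b+F(\Sigma)-\epsilon\;\le\;Q(\cP)\;\le\;P(\cP)\;\le\;b+F(\Sigma)+\epsilon .
\]
\end{theorem}

The closest earlier statement is Proposition~4 of \cite{xiao}. It realizes an
entropy difference such as (\ref{E:F}), for arbitrary families of states, as the
coherent information of an unrestricted channel. Theorem~\ref{T:real} needs a
different construction, and it also controls the private capacity.

\begin{corollary}\label{C:cor}
{\rm(i)} For multi-qubit Bell-diagonal states with rational weights, neither the
one-way distillable entanglement nor the one-way secret key rate \cite{dw} can be
computed to within a fixed additive error.

{\rm(ii)} No algorithm finds, for each Pauli channel, a block length $n$ at which
$\frac1n\max_\rho I_c(\rho)\ge Q-C$.

{\rm(iii)} Theorem~\ref{T:main} remains true if every $p(\sigma)$ is required to
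be positive.
\end{corollary}

\section{Where does the difficulty come from?}
\label{S:hard}

Sign systems are more general than they look. A tensor product of sign states is
a sign state. Classical bits can be written in the orthogonal sign states
$|\pm\rangle$. If $1/t$ is an integer, the two qubit states
\begin{equation}
\sqrt{1-t}\,|0\rangle\pm\sqrt t\,|1\rangle
\label{E:weak}
\end{equation}
have overlap $1-2t$. So do two sign states of length $1/t$ that differ in one
sign, and hence the two pairs are related by an isometry. Finally, random choices
with rational, letter-dependent probabilities can be made from one uniform
$\omega$.

\begin{proposition}[Xiao \cite{xiao}]\label{P:xiao}
There is an algorithm that, given a program $e$ and an integer $j\ge64$, either
decides whether $e$ halts, or outputs a sign system $\Sigma_{e,j}$ and rationals
$l_{e,j}<h_{e,j}$ with these properties. If $e$ halts, then
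$F(\Sigma_{e,j})\ge h_{e,j}$ for every $j$. If $e$ does not halt, then
$F(\Sigma_{e,j})\le l_{e,j}$ for all sufficiently large $j$.
\end{proposition}

Here is how to read this statement off from \cite{xiao}. In the next three
paragraphs only, I use that paper's symbols, numbering and units.

Its Proposition~2 attaches to $e$ a permutation test and a rational $g>0$. If $e$
halts, some finite action passes the test perfectly. Otherwise every finite action
is rejected with probability at least $g$. Tests with no generators, no words or
no admissible letters are decided outright. For the other tests, its Section~3
builds two families of states from integers $j,H,\ell$, with $\gamma=2^{-32j}$,
$u=\gamma^{12}$ and $t=u^\ell$. Each state is a rational mixture of products of a
classical record, qubits of the form (\ref{E:weak}) with parameter $u$ or $t$, and
fixed pure states in positions marked by the record. The score $\mathcal S$ of its
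Eq.~(6) is the entropy difference of the two families minus a computable cost per
letter. So $\sup\mathcal S/n$ is the value of a sign system.

Two facts are proved there. Fix $0<\vartheta<1$ and put
$\Gamma=\vartheta\tau h_tB_*Hd$.
\begin{itemize}
\item (Eq.~(13).) A perfect action gives an input law with
\[
\mathcal S/n\ge Hk+a-w_a(v)-2\tau h_t\gamma^2e_\ell Hd .
\]
\item (Proposition~6.) Let $j$ be sufficiently large, $Hd\ge\gamma^{-6}$ and
$\ell\ge2$. Any input law with $\mathcal S/n\ge Hk+a-\Gamma$ gives an action whose
rejection probability is at most
$2dD_w\vartheta/(\alpha^2d_r\Delta^2)+g/8+o(1)$. The last term tends to zero as
$j\to\infty$, uniformly in $n$, $H$, $\ell$ and the law.
\end{itemize}

Choose $\vartheta$ so that the first term of this rejection bound is at most
$g/8$. Since $e_\ell\to0$, we can choose $\ell$ with
$2\gamma^2e_\ell\le\vartheta B_*/4$. By Eq.~(12) there, $v$ and $w_a(v)$ decay
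exponentially in $H$, so we can then choose $H\ge\gamma^{-6}$ with $v<1/2$ and
$w_a(v)\le\Gamma/4$. The value is at least $Hk+a-\Gamma/2$ if $e$ halts. If $e$
does not halt and $j$ is large, it is at most $Hk+a-\Gamma$. Two rationals between
these numbers give Proposition~\ref{P:xiao}.

\begin{proof}[Proof of Theorem~\ref{T:main} from Theorem~\ref{T:real}]
Suppose that $Q$ or $P$ can be computed to within $C$. The channel
$\cP^{\otimes r}$ is Pauli and has $r$ times the capacity of $\cP$, so that
capacity can be computed to any accuracy. By Theorem~\ref{T:real}, so can $F$.
Now run $e$. In parallel, for $j=64,65,\dots$, estimate $F(\Sigma_{e,j})$ to within
$(h_{e,j}-l_{e,j})/3$, and stop if the estimate lies below the midpoint of
$l_{e,j}$ and $h_{e,j}$. Exactly one of the two processes stops. This decides the
halting problem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:cor}]
One use of $\cP$ creates the Bell-diagonal state with weights $p$. Teleportation
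through this state implements $\cP$, using forward public communication
\cite{bdsw}. Such communication increases neither $Q$ nor $P$ \cite{bkn,devetak}.
So the two rates in (i) equal $Q(\cP)$ and $P(\cP)$. Part (ii) holds because the
maximum at a given $n$ is computable. For (iii), mix $p$ with a little of the
uniform distribution and use the explicit continuity bounds of \cite{ls}.
\end{proof}

\section{How can Pauli noise express it?}
\label{S:proof}

The sender, Alice, will do the nonlinear work and prepare the non-stabilizer state
herself. The channel spot-checks her, and rewards passing the checks with coherent
information. The checks tell nobody which letter she chose. They can only certify
her input up to a Pauli shift, but this shift will turn out to be harmless.

Checking some copies and using another is the cut-and-choose method of
cryptography. Opening one view of a shared computation is the idea of Ishai,
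Kushilevitz, Ostrovsky and Sahai \cite{ikos}, and the particular sharing below is a
one-time truth table \cite{ikmop}. The exchange of Bob's outputs for Eve's follows
Csisz\'ar and K\"orner \cite{ck}.

A {\it coin} is a random variable that is independent of the input, drawn afresh
for each use, and announced to Bob and Eve. Its entropy cancels from $S(B)-S(E)$.
All entropies below are conditional on the coins, and so are averages over them.
I write $e_x$ for a unit vector over $\F$.

I will use the Alicki--Fannes--Winter inequality \cite{winter16} as follows. Put
\[
\varphi_d(\epsilon)=2\epsilon\ln d+(1+\epsilon)\ln(1+\epsilon)-\epsilon\ln\epsilon .
\]
This function is increasing and concave, and tends to $0$ with $\epsilon$. Let
$\rho_0,\dots,\rho_n$ be states on $n$ systems, each of dimension at most $d$.
Suppose that each consecutive pair agrees once some one system is traced out, and
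that the mean of the distances $\frac12\|\rho_i-\rho_{i-1}\|_1$ is at most
$\epsilon$. Each change of entropy is then a change of the conditional entropy of
one system, so
\begin{equation}
|S(\rho_n)-S(\rho_0)|\le n\varphi_d(\epsilon).
\label{E:afw}
\end{equation}
By concavity, (\ref{E:afw}) can be averaged over further classical variables.

\subsection{The randomness can be made public.}

A {\it public} sign system has no cost, and its variable $\omega$ is a coin. Its
value is given by (\ref{E:F}) with both entropies conditional on
$(\omega_1,\dots,\omega_n)$. This value is nonnegative, since a constant letter
gives pure states.

\begin{lemma}\label{L:public}
Given a sign system $\Sigma$ and $\epsilon>0$, one can compute a public sign system
$\Sigma'$ and a computable real $b$ with $|F(\Sigma')-F(\Sigma)-b|\le\epsilon$.
\end{lemma}

\begin{proof}
First remove the cost. Give Bob a string $N$ of $r$ further bits per use. Given the
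letter $a$, they are independent and equal $1$ with probability
$p_a=\frac14-c(a)/(r\ln3)$. Let $\pi$ be the product law with probability
$\frac14$, and let $h$ be the binary entropy. Then
\[
S(BN)=S(B)+nr\,h(\tfrac14)-\E\sum_ic(a_i)-D(\rho_{BN}\|\rho_B\otimes\pi).
\]
By joint convexity, the last term lies between $0$ and
\[
nr\max_aD(p_a\|\tfrac14)\le\tfrac{16}3\,nr\max_a(p_a-\tfrac14)^2=O(n/r).
\]
Take $r$ large, and then approximate the $p_a$ by rationals. So we may assume $c=0$.

The new letter is $(a,\omega_1,\dots,\omega_K)$ and the coin is a uniform
$s\in\mathbb Z_K$. Bob receives $\psi_{v(a,\omega_s)}$ and the classical values
$\omega_j$ for $j\ne s$. Eve receives $\psi_{w(a,\omega_s)}$. Put
$b=(K-1)\ln|\Omega|$. Independent uniform $\omega_j$ show that
$F(\Sigma')\ge F(\Sigma)+b$.

For the converse, take any law on $n$ new letters. For a string of coins $s$, let
$\omega(s)=(\omega_{i,s_i})_{i\le n}$, and let $B,E$ be the sign states made from
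$a=(a_i)$ and $\omega(s)$. Define
\[
\Delta=nb-S\big(\omega(s+1),\dots,\omega(s+K-1)\big),\qquad
\delta=n\ln|\Omega|-S(\omega(s)|a).
\]
The new entropy difference is at most $nb-\Delta+S(B)-S(E)$. If
$\Delta\ge n\ln(kk')$, this is at most $n(b-\ln k')\le n(b+F(\Sigma))$. So assume
$\Delta<n\ln(kk')$. Each $s+j$ has the same law as $s$, so subadditivity gives
\[
(K-1)\delta\le\Delta+n\ln|\cA|\le n\ln(kk'|\cA|).
\]
Replace the entries of $\omega(s)$ by fresh uniform ones, from the last to the
first. By the chain rule and Pinsker's inequality, the steps have mean distance at
most $\sqrt{\delta/2n}$. After all the replacements, $S(B)-S(E)\le nF(\Sigma)$. By
(\ref{E:afw}), the error per use tends to zero at an explicit rate as $K\to\infty$.
\end{proof}

From now on $\Sigma$ is public, and I call its coin $s$. By repeating letters and
tensoring with a fixed sign state, we may assume that $\cA=\mathbb Z_N$ with
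$N\ge3$, and that $k$ is even and at least $6$.

\subsection{Noisy parities can enforce a flat distribution.}

A {\it test} on a classical variable $Y\in\F^r$ is specified by an integer
$\kappa\ge1$, a set $\Phi\subseteq\F^r\setminus\{0\}$ of forbidden differences, and
a rational $0<\gamma\le\frac12$. It uses two independent coins. The first is a
vector $\ell\in\F^r$ with law
\[
\pi(\ell)=2^{-r}\Big(1+2^{-r}\sum_{d\in\Phi}(-1)^{\ell\cdot d}\Big),
\]
so that
\begin{equation}
\E_\ell(-1)^{\ell\cdot d}=\mathbf 1[d=0]+2^{-r}\mathbf 1[d\in\Phi].
\label{E:pi}
\end{equation}
The second shows heads with probability $\gamma^2/2\kappa$. Bob's record
$\mathsf b$ is the bit $\ell\cdot Y$, flipped with probability $(1-\gamma)/2$.
Eve's record $\mathsf e$ is $Y$ on heads, and is blank otherwise.

For a law $\nu$ on $\F^r$, with independent samples $Y,Y'$, define the
{\it defect}
\[
\delta(\nu)=\sum_y\nu(y)\big[\kappa\nu(y)-1-\ln(\kappa\nu(y))\big]
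+\kappa2^{-r}\Pr[Y+Y'\in\Phi].
\]
It is continuous and nonnegative. It vanishes exactly when $\nu$ is uniform on
$\kappa$ points, no two of which differ by an element of $\Phi$.

\begin{lemma}\label{L:test}
Let $W$ be any quantum system correlated with $Y$, and let the coins of the test be
independent of $YW$. Put $g=\ln2-\gamma^2(1+\ln\kappa)/2\kappa$. There is a number
$\delta\ge0$ such that
\[
\Big|S(\mathsf b|W)-S(\mathsf e|W)-g+\frac{\gamma^2}{2\kappa}\,\delta\Big|\le\gamma^3 .
\]
If $W$ is classical, $\delta$ is the mean defect of the conditional law of $Y$.
\end{lemma}

\begin{proof}
Write the joint state as $\sum_y|y\rangle\langle y|\otimes\sigma_y$, and work on the
support of $\sigma=\sum_y\sigma_y$. The derivative of the logarithm at $\sigma$ is
the positive map
\[
J_\sigma(X)=\int_0^\infty(\sigma+x)^{-1}X(\sigma+x)^{-1}\,dx .
\]
Since $J_\sigma(\sigma)=I$, the numbers $q(y,y')=\tr\sigma_yJ_\sigma(\sigma_{y'})$
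form a probability distribution. For classical $W$, it is the law of two samples of
$Y$ that are independent given $W$.

Fix $\ell$ and let $\Delta=\sum_y(-1)^{\ell\cdot y}\sigma_y$. Then
$-\sigma\le\Delta\le\sigma$, and
\[
m_\ell:=\tr\Delta J_\sigma(\Delta)=\E_q(-1)^{\ell\cdot(y+y')}\in[0,1].
\]
For this $\ell$ we have $S(\mathsf b|W)=\ln2-\phi(\gamma)$, where
\[
\phi(x)=\frac12\sum_\pm\tr(\sigma\pm x\Delta)\ln(\sigma\pm x\Delta)-\tr\sigma\ln\sigma .
\]
Here $\phi(0)=\phi'(0)=0$ and
$\phi''(x)=\frac12\sum_\pm\tr\Delta J_{\sigma\pm x\Delta}(\Delta)$. The integral
formula shows that $\tr\Delta J_\sigma(\Delta)$ decreases as $\sigma$ increases in
operator order, and that $J_{c\sigma}=J_\sigma/c$. For $0\le x\le\gamma$, therefore,
$\phi''(x)$ lies between $m_\ell/(1+\gamma)$ and $m_\ell/(1-\gamma)$. It follows that
$|\phi(\gamma)-\gamma^2m_\ell/2|\le\gamma^3$.

Also $S(\mathsf e|W)=(\gamma^2/2\kappa)S(Y|W)$. Averaging over $\ell$ with
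(\ref{E:pi}) gives the claimed estimate, with
\[
\delta=\big[S(Y|W)+\kappa\,q(y=y')-1-\ln\kappa\big]+\kappa2^{-r}q(y+y'\in\Phi).
\]
For classical $W$ this is the mean defect. It remains to show that the bracket is
nonnegative. I use a standard way of bounding relative entropy by its quadratic form
(compare \cite{gr}). Operator concavity of the logarithm gives
$\ln(\kappa\sigma_y)\le\ln\sigma+J_\sigma(\kappa\sigma_y-\sigma)$. Multiply by
$\sigma_y$, take the trace and sum over $y$. The result is
\[
\ln\kappa-S(Y|W)\le\kappa\,q(y=y')-1 .
\]
Singular $\sigma_y$ are covered by continuity.
\end{proof}

A {\it unit-vector test} has $\kappa=r\ge5$, and $\Phi$ is the set of vectors whose
weight is neither $0$ nor $2$. Its defect vanishes exactly when $Y$ is uniform on a
translate $\theta+\{e_1,\dots,e_r\}$. Indeed, translate one of the $r$ support points
to $0$. The others become $r-1\ge4$ edges of a graph, any two of which meet. Such
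edges form a star. If its centre is $x$, the translated support is
$e_x+\{e_1,\dots,e_r\}$.

\subsection{Six tests certify a letter without revealing it.}

Let $\mathcal T$ be the set of all tables $t:\cA\to\F^\cA$. For $\alpha\in\cA$, let
$D_\alpha$ be the table $\beta\mapsto e_{\alpha+\beta}$. Put
$\mathcal X=\cA\times\mathcal T$. Define four linear maps on $\F^{\mathcal X}$ by
\begin{align*}
\mathrm{pos}\,e_{(\alpha,t)}&=e_\alpha,&
\mathrm{tab}\,e_{(\alpha,t)}&=e_t,\\
\mathrm{ev}\,e_{(\alpha,t)}&=t(\alpha),&
\mathrm{tab}'\,e_{(\alpha,t)}&=e_{t+D_\alpha}.
\end{align*}
Let $\cZ$ be the linear space of triples $z=(u_1,u_2,u_3)$ of vectors in
$\F^{\mathcal X}$ with
\begin{equation}
\mathrm{tab}\,u_1=\mathrm{tab}\,u_2,\qquad
\mathrm{tab}'u_1=\mathrm{tab}\,u_3,\qquad
\mathrm{pos}\,u_2=\mathrm{pos}\,u_3 .
\label{E:Z}
\end{equation}
Put $x(z)=\mathrm{ev}\,u_2+\mathrm{ev}\,u_3\in\F^\cA$.

A {\it slot} consists of a classical $z\in\cZ$ and a register $C$ of $k$ qubits. The
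{\it honest} slot for the letter $a$ has $C$ in the state
$|\chi\rangle=k^{-1/2}\sum_b|e_b\rangle$. Its classical part is made from a uniform
$(\alpha,t)\in\mathcal X$:
\[
u_1=e_{(\alpha,t)},\qquad u_2=e_{(a-\alpha,t)},\qquad u_3=e_{(a-\alpha,\,t+D_\alpha)} .
\]
Then $x(z)=D_\alpha(a-\alpha)=e_a$. Each single $u_\lambda$ is a uniformly random
unit vector, whatever $a$ is.

There are six tests on a slot.
\begin{itemize}
\item Tests 1, 2 and 3 are unit-vector tests on $u_1$, $u_2$ and $u_3$.
\item Test 4 is a unit-vector test on the outcome of measuring $C$ in the
computational basis.
\item Test 5 acts on the outcome of measuring $Z\otimes Z$ and $X\otimes X$ on each
of the pairs $(1,2),(3,4),\dots,(k-1,k)$ of $C$. Test 6 does the same with the pairs
$(2,3),(4,5),\dots,(k,1)$. Both have $\Phi=\emptyset$ and
$\kappa=(k/2)2^{k/2-1}$.
\end{itemize}
To test a slot, a uniform coin $\lambda$ chooses one of the six. For a slot state
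$\rho$, let $\delta(\rho)$ be the mean over $\lambda$ of the defect of test $\lambda$
divided by its $\kappa$. From now on, $g$ is the mean of the six constants in
Lemma~\ref{L:test}.

A {\it frame} is a vector $\theta\in\F^\cA$ together with a Pauli operator $\sigma$ on
$C$. Its projector $\Pi$ asserts that $x(z)\in\theta+\{e_a:a\in\cA\}$ and that $C$ is
in the state $\sigma|\chi\rangle$.

\begin{lemma}\label{L:rigid}
Honest slots have $\delta(\rho)=0$. Given a rational $\eta>0$, one can compute
$\Lambda$ such that every slot state $\rho$ satisfies
\begin{equation}
\min_{\mathrm{frames}}\,(1-\tr\Pi\rho)<\eta+\Lambda\,\delta(\rho).
\label{E:rigid}
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\delta(\rho)=0$. I will show that the left side of (\ref{E:rigid})
vanishes.

Tests 1--3 give $u_\lambda=\theta_\lambda+e_{U_\lambda}$, with $\theta_\lambda$ fixed
and $U_\lambda$ uniform on $\mathcal X$. Each equation in (\ref{E:Z}) then says that
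$e_V+e_{V'}$ is constant, where $V,V'$ are random variables and $V$ takes at least
three values. A nonzero constant would confine $V$ to two values, so $V=V'$ almost
surely. Hence $U_1=(\alpha,t)$, $U_2=(\beta,t)$ and $U_3=(\beta,t+D_\alpha)$ for some
random $\alpha,\beta,t$. Therefore
\[
x(z)=\mathrm{ev}\,\theta_2+\mathrm{ev}\,\theta_3+e_{\alpha+\beta}.
\]

Now consider $C$. Conjugation by a Pauli operator only translates the outcomes of
Tests 4--6. By Test 4, we may thus assume that the state $\rho^C$ is supported on the
span of the $|e_b\rangle$, with diagonal entries $1/k$. In Test 5 or 6, exactly one
pair $(b,b')$ has odd parity. The other pairs are in the state $|00\rangle$ and give
uniform $X\otimes X$ outcomes. So the possible outcomes have probabilities
\[
2^{-(k/2-1)}\big(1/k\pm\mathrm{Re}\,\rho^C_{bb'}\big).
\]
The defect is zero exactly when $\mathrm{Re}\,\rho^C_{bb'}=\pm1/k$ for all the pairs.
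This holds for $|\chi\rangle$, which proves the first claim of the lemma. In general,
positivity then puts $|e_b\rangle\mp|e_{b+1}\rangle$ in the kernel of $\rho^C$ for
$b=1,\dots,k-1$. So $\rho^C$ is the state $|\chi\rangle$ up to $Z$ operators, and some
frame has $\tr\Pi\rho=1$.

Both sides of (\ref{E:rigid}) are continuous on the compact set of slot states. On
the compact subset where the left side is at least $\eta$, the function $\delta$ is
positive. So a suitable $\Lambda$ exists. Both sides have computable moduli of
continuity, so a true strict inequality can be certified on a fine enough net. A search
over integers $\Lambda$ and over nets therefore ends.
\end{proof}

\subsection{Cheating on the tests does not pay.}

Let $V_s$ and $V'_s$ be the linear maps with $V_se_a=v(a,s)$ and $V'_se_a=w(a,s)$.
Consider the following pair of outputs.

The input to one use is $K$ slots. The vector $(z_1,\dots,z_K)$ is restricted to the
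linear subspace on which all the $x(z_j)$ have a common value $x$. A uniform coin
$J\in\{1,\dots,K\}$ selects one slot. All the others are tested, with independent
coins. Besides their test records, the two parties receive {\it main signals}. Bob
receives the register $C_J$ after the operator $Z^{V_sx}$ has been applied to it. Eve
receives $\psi_{V'_sx}$.

For $n$ uses, let $B,E$ be the main signals, and let $W_0,W_1$ be the records of Bob
and Eve. Put
\[
f=S(BW_0)-S(EW_1).
\]
The input may be correlated, and the registers $C$ may be entangled, across all slots
and uses.

\begin{lemma}\label{L:tested}
Given $\epsilon>0$, one can compute $K$ and $\gamma$ such that $\sup f/n$, taken over
all $n$ and all inputs, is within $\epsilon$ of $F(\Sigma)+(K-1)g$.
\end{lemma}

\begin{proof}
Let $d=\max(k,k')$, and let $d'=2^d$, which bounds the dimension of either main signal.
Choose $\eta$ with $2\varphi_{d'}(2\sqrt{2\eta})\le\epsilon/2$, and take $\Lambda$ from
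Lemma~\ref{L:rigid}. Choose integers $\Lambda'\ge2k\Lambda/\eta$ and
$m\ge\max(2,2\Lambda'/\epsilon)$. Put $\gamma=1/m$ and $K=1+\Lambda'm^2$. Then
\[
(K-1)\gamma^2=\Lambda',\qquad(K-1)\gamma^3\le\epsilon/2 .
\]

{\it Lower bound.} Draw $(a_1,\dots,a_n)$ from any law, and prepare honest slots,
independently given the letters. Only one test is applied to each tested slot, so the
records are independent of each other and of the main signals. Each tested slot
contributes at least $g-\gamma^3$ to $f$. The state $Z^v|\chi\rangle$ is an isometric
image of $\psi_v$, so the main signals are those of $\Sigma$. This proves the lower
bound.

{\it Interpolation.} Now fix any input. For $0\le t\le1$, form $W_t$ by taking, for
each tested slot independently, Eve's record with probability $t$ and Bob's record
otherwise. Treat these choices as coins. Let $M$ be $B$, $E$ or the trivial system. The
entropy $S(MW_t)$ is a polynomial in $t$, and
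\begin{equation}
-\frac{d}{dt}S(MW_t)=\sum_{\text{tested slots}}
\big[S(\mathsf b|MW_t^-)-S(\mathsf e|MW_t^-)\big],
\label{E:deriv}
\end{equation}
where $W_t^-$ omits the slot in question. By Lemma~\ref{L:test}, each term is at most
$g+\gamma^3$, even when $M$ is quantum. Put $G=n(K-1)(g+\gamma^3)$. Integrate
(\ref{E:deriv}) from $0$ to $t$ with $M=B$, and from $t$ to $1$ with $M=E$. For every $t$
this gives
\begin{equation}
f\le G+S(B|W_t)-S(E|W_t).
\label{E:hybrid}
\end{equation}

Next take $M$ trivial, so that the conditioning is classical. Let $\bar\delta(t)$ be the
mean of $\delta(\rho)$, where $\rho$ is the state of a random tested slot given $W_t^-$.
Since $f\le S(W_0)-S(W_1)+nk\ln2$, we get
\[
f\le G+nk\ln2-\frac{n\Lambda'}2\int_0^1\bar\delta(t)\,dt .
\]
If $f\le G$ we are done, because $F(\Sigma)\ge0$. Otherwise we can fix a $t$ with
$\bar\delta(t)\le2k/\Lambda'\le\eta/\Lambda$.

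{\it The frames.} For each use $i$, draw an independent auxiliary coin $J_i'$ uniformly
among the indices other than $J_i$. The random tested slot can be taken to be $(i,J_i')$
with $i$ uniform. Its record $W_t^-$ omits both $(i,J_i)$ and $(i,J_i')$, and the
experiment that produces this record is symmetric under exchanging $J_i$ and $J'_i$. So,
given the same record, the {\it selected} slot $(i,J_i)$ also has mean defect
$\bar\delta(t)$, on average over $i$.

Choose the best frame $(\theta_i,\sigma_i)$ for this conditional state. It is a function
of $W_t$ and the coins, and does not depend on the coins $s$. By Lemma~\ref{L:rigid},
the selected slots fail their projectors with mean probability at most $2\eta$.

{\it Repair.} Condition on $W_t$ and on all coins except the $s_i$. The frames are now
fixed. Let $p_i$ be the failure probability at use $i$. One use at a time, measure the
frame projector on $(x_i,C_{i,J_i})$. On failure, reset this pair to
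$(\theta_i+e_0,\sigma_i|\chi\rangle)$. Such a step leaves the joint state of the other
uses unchanged. By the gentle measurement lemma \cite{winter99}, it moves the whole state
by a distance of at most $\sqrt{p_i}+p_i/2\le2\sqrt{p_i}$. By (\ref{E:afw}), the repair
changes $S(B|W_t)-S(E|W_t)$ by at most $2n\varphi_{d'}(2\sqrt{2\eta})\le n\epsilon/2$.

After the repair, $x_i=\theta_i+e_{a_i}$ for some random letters $a_i$, and the selected
registers are in the pure product state $\bigotimes_i\sigma_i|\chi\rangle$. Given the
coin $s=s_i$, Bob's main signal at use $i$ is, up to a sign,
\[
\sigma_iZ^{V_s\theta_i}\,Z^{v(a_i,s)}|\chi\rangle .
\]
Eve's is $\psi_{w(a_i,s)}$ conjugated by the diagonal sign matrix of $V'_s\theta_i$.
These are the signals of $\Sigma$ up to known local isometries, and the law of the
letters is independent of the $s_i$. Their entropy difference is therefore at most
$nF(\Sigma)$. Now (\ref{E:hybrid}) gives $f/n\le F(\Sigma)+(K-1)g+\epsilon$.
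\end{proof}

\subsection{The leftover input can be hidden from both parties.}

Given the coins, the two outputs above can be produced by Clifford gates and Pauli noise,
as follows.

Store the coordinates of $(z_1,\dots,z_K)$, in some basis of their subspace, on qubits.
In each slot chosen for Test 5 or 6, rotate the Bell bases to the computational basis.
Let $T$ consist of the coordinate qubits and all the $C_j$ with $j\ne J$, and let $\tau$
be its number of qubits. Every tested outcome $Y$, and also $V_sx$ and $V_s'x$, is now a
linear function of the computational basis value of $T$.

Use CNOT gates from $T$ to write each $\ell\cdot Y$ on a fresh qubit for Bob and, on
heads, to write $Y$ on fresh qubits for Eve. Flip each of Bob's bits with probability
$(1-\gamma)/2$. Use controlled-$Z$ gates from $T$ to apply $Z^{V_sx}$ to $C_J$, and give
$C_J$ to Bob. Finally, apply to $T$ the $Z$-type Pauli error $(-1)^{(V'_sx)_b}$, where
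$b\in\{1,\dots,k'\}$ is uniform and unannounced. Given the basis value of $T$, the
purification of this error is exactly $\psi_{V_s'x}$.

Call Bob's system $B_0$. Let $E_0$ be Eve's qubits together with the purifications of all
the noise. Tracing out $T$ dephases its basis value. On Eve's side, the purified bit flips
are then independent of everything else she holds. So, for every input to $n$ uses,
\begin{equation}
S(B_0)-S(E_0)=f-n(K-1)\,h\big(\tfrac{1-\gamma}2\big),
\label{E:B0}
\end{equation}
where $f$ is evaluated on the input with its coordinate qubits measured. Moreover, $E_0$
can be prepared by measuring $T$. It is thus separable from any reference system $R$, and
\begin{equation}
S(R|E_0)\ge0 .
\label{E:sep}
\end{equation}

In a channel, $T$ has to go to somebody. I hide it with a quantum one-time pad \cite{amtw},
whose key is extracted by a random Clifford operation as in data hiding \cite{dlt}. Fix an
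integer $K'\ge2$, and add to the input a register $M$ of $L=4\tau K'$ qubits. Apply a
uniformly random Clifford unitary to $M$, chosen by a coin. Let $D$ be the first $2\tau$
qubits of the result, and let $M'$ be the rest. Apply to $T$ the Pauli operator controlled
by $D$. Give $B_0TM'$ to Bob and $E_0D$ to Eve. Call the resulting channel $\cN$.

\begin{lemma}\label{L:hide}
Let $d$ bound the dimension of $E_0T$ for one use, given the coins. Put
$b_1=(L-3\tau)\ln2$ and $\epsilon_1=(\ln2+2\ln d)/K'$. Every input to $n$ uses of $\cN$
satisfies
\[
-n\epsilon_1\;\le\;I_c\;\le\;S(B_0)-S(E_0)+n(b_1+\epsilon_1).
\]
If the registers $M$ are maximally mixed and independent of the rest, then
$I_c=S(B_0)-S(E_0)+nb_1$.
\end{lemma}

\begin{proof}
In the last case, $TM'$ is maximally mixed and independent of $B_0$, and $D$ is maximally
mixed and independent of $E_0$. This gives the equality.

For the bounds, symbols denote the systems of all $n$ uses, and I fix every coin except the
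Clifford unitaries. Write
\[
\df(D|W)=\ln\dim D-S(D|W).
\]
This is the relative entropy of $\rho_{DW}$ with respect to $(I/\dim D)\otimes\rho_W$. I
claim that, before the pad is applied, any system $W$ disjoint from $M$ satisfies
\begin{equation}
\df(D|W)\le\big(n\ln2+2S(W)\big)/K'.
\label{E:key}
\end{equation}

To see this, let $H$ consist of the first $L/2$ qubits of each rotated $M$. Expand
$\tr\rho_H^2$ in Pauli operators. A random Clifford unitary maps each nonidentity Pauli
operator to a uniformly random one, up to sign. Hence
\[
\E\tr\rho_H^2=2^{-nL/2}\sum_\sigma\langle\sigma\rangle^2
\Big(\frac{2^L-1}{4^L-1}\Big)^{|\sigma|}.
\]
Here $\sigma$ ranges over the Pauli operators on the input registers $M$, and $|\sigma|$
counts the uses on which it is nontrivial. The operators supported on a given set of $j$
uses have $\sum\langle\sigma\rangle^2\le2^{Lj}$, and the fraction is at most $2^{-L}$. So
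each of the $2^n$ sets of uses contributes at most $1$ to the sum. Since
$S(\rho)\ge-\ln\tr\rho^2$, Jensen's inequality gives $\df(H)\le n\ln2$. Therefore
$\df(H|W)\le n\ln2+2S(W)$.

Split $H$ into $K'$ blocks, each with $2\tau$ qubits per use. By strong subadditivity, the
quantities $\df(\text{block}|W)$ sum to at most $\df(H|W)$. They all equal $\df(D|W)$,
because the law of the Clifford unitary is invariant under permuting its output qubits. This
proves (\ref{E:key}).

Let $R$ purify the whole input, and let $W$ be $E_0$ or $RE_0$. Applying the pad and tracing
out $T$ maps $I\otimes\rho_{WT}$ to $I\otimes\rho_W$. By data processing and (\ref{E:key}),
after the pad we have
\begin{equation}
\df(D|W)\le\big(n\ln2+2S(WT)\big)/K',
\label{E:key2}
\end{equation}
where the right side is evaluated before the pad.

With $W=E_0$, the right side is at most $n\epsilon_1$. So
$S(E_0D)\ge S(E_0)+2\tau n\ln2-n\epsilon_1$. Together with
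$S(B_0TM')\le S(B_0)+n(L-\tau)\ln2$, this is the upper bound.

For the lower bound put $y=S(R|E_0)$, which is nonnegative by (\ref{E:sep}). The global state
is pure, so
\[
I_c=S(RE_0D)-S(E_0D)\ge y-\df(D|RE_0).
\]
Also $S(RE_0T)\le y+n\ln d$. By (\ref{E:key2}),
$I_c\ge(1-2/K')y-n\epsilon_1\ge-n\epsilon_1$.
\end{proof}

\subsection{The result is a Pauli channel.}

\begin{proof}[Proof of Theorem~\ref{T:real}]
Apply Lemmas~\ref{L:public}, \ref{L:tested} and \ref{L:hide} with small enough errors, use
(\ref{E:B0}), and round the total additive constant to a rational $b$. We obtain a channel
$\cN$ with $Q(\cN)\ge b+F(\Sigma)-\epsilon$ such that, for every $n$ and every input,
\begin{equation}
-\epsilon/2\;\le\;I_c/n\;\le\;b+F(\Sigma)+\epsilon/2 .
\label{E:both}
\end{equation}
Here $\Sigma$ is the original sign system. All the probabilities in $\cN$ are rational.

Given the coins, $\cN$ appends qubits in the state $|0\rangle$, applies Clifford gates and
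Pauli noise, and discards Eve's qubits. Pad the circuits so that the number of appended qubits
is the same for all coins. Instead of discarding a qubit, we may apply a uniformly random Pauli
error to it and give it to Bob. Commute all the errors to the start of the circuit. Bob knows
the coins, so he can undo the Clifford gates. The appended qubits are then left in a
computational basis state. Let $\phi$ be a bit string that encodes this state and the coins. Up
to reversible operations by Bob, which do not change $I_c$, the channel is
\[
\cN(\rho)=\sum_{\phi,\sigma}p(\phi,\sigma)\,|\phi\rangle\langle\phi|\otimes\sigma\rho\sigma ,
\]
with computable rational probabilities $p(\phi,\sigma)$.

Add an input register with as many qubits as $\phi$ has bits. Let $\cP$ be the Pauli channel
with errors $X^\phi Z^\mu\otimes\sigma$, where $(\phi,\sigma)$ has law $p$ and $\mu$ is uniform
and independent. With the new register in the state $|0\rangle$, this channel is $\cN$. Hence
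$Q(\cP)\ge Q(\cN)$.

Conversely, let $\mathcal D$ be complete dephasing of the new register, with outcome $y$. Bob
can obtain the output of $\cP$ from that of $\mathcal D\otimes\cN$ by replacing $(y,\phi)$ with
$y+\phi$. So $P(\cP)\le P(\mathcal D\otimes\cN)$. Both outputs of $\mathcal D\otimes\cN$ contain
the classical value $y$. Its coherent information, on any number of uses, is therefore an average
over $y$ of coherent informations of $\cN$, and obeys (\ref{E:both}). Formula (\ref{E:cap}) now
gives $P(\cP)\le b+F(\Sigma)+\epsilon$.
\end{proof}

\section{Which challenges remain?}
\label{S:open}

A first challenge is to fix the number of qubits. In Theorem~\ref{T:real} it grows with the
instance and with the accuracy. The result therefore says nothing about the qubit depolarizing
channel, and it does not exhibit a single Pauli channel whose capacity is an uncomputable number.

A second challenge is the classical capacity of Pauli channels. The tests used here balance Bob's
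entropy against Eve's, whereas the classical capacity of a Pauli channel depends on Bob's entropy
alone.

A third challenge is two-way communication. Corollary~\ref{C:cor} concerns one-way protocols, and
the proof gives no control over what Bob could gain by talking back.

A fourth challenge is to locate the boundary. The quantum capacity has a single-letter formula at
low noise, and is uncomputable for Pauli noise in general. It would be useful to know which
assumptions on the errors, such as locality of their correlations, restore computability.

\begin{thebibliography}{99}

\bibitem{lo} H.-K. Lo, {\it Why Quantum Information Processing}, arXiv preprint (September 2003).

\bibitem{devetak} I. Devetak, IEEE Trans. Inf. Theory {\bf 51}, 44 (2005).

\bibitem{cwy} N. Cai, A. Winter and R. W. Yeung, Probl. Inf. Transm. {\bf 40}, 318 (2004).

\bibitem{cubitt} T. Cubitt, D. Elkouss, W. Matthews, M. Ozols, D. P\'erez-Garc\'ia and
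S. Strelchuk, Nat. Commun. {\bf 6}, 6739 (2015).

\bibitem{bmz} A. Bhattacharyya, A. Mehta and Y. Zhao, {\it On the undecidability of quantum
channel capacities}, arXiv:2601.22471.

\bibitem{xiao} M. Xiao, {\it The uncomputability of quantum capacity}, arXiv:2612.19998.

\bibitem{mip} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen,
$\mathrm{MIP}^*=\mathrm{RE}$, arXiv:2001.04383.

\bibitem{bclv} L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, {\it The Aldous--Lyons
Conjecture I: Subgroup Tests}, arXiv:2408.00110.

\bibitem{bcv} L. Bowen, M. Chapman and T. Vidick, {\it The Aldous--Lyons Conjecture II:
Undecidability}, arXiv:2501.00173.

\bibitem{bdsw} C. H. Bennett, D. P. DiVincenzo, J. A. Smolin and W. K. Wootters,
Phys. Rev. A {\bf 54}, 3824 (1996).

\bibitem{dss} D. P. DiVincenzo, P. W. Shor and J. A. Smolin, Phys. Rev. A {\bf 57}, 830 (1998).

\bibitem{low} {\it Single-letter quantum capacity of low-noise channels}, arXiv:2612.22841.

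\bibitem{dw} I. Devetak and A. Winter, Proc. R. Soc. A {\bf 461}, 207 (2005).

\bibitem{bkn} H. Barnum, E. Knill and M. A. Nielsen, IEEE Trans. Inf. Theory {\bf 46}, 1317 (2000).

\bibitem{ls} D. Leung and G. Smith, Commun. Math. Phys. {\bf 292}, 201 (2009).

\bibitem{ikos} Y. Ishai, E. Kushilevitz, R. Ostrovsky and A. Sahai, {\it Zero-knowledge from
secure multiparty computation}, STOC 2007.

\bibitem{ikmop} Y. Ishai, E. Kushilevitz, S. Meldgaard, C. Orlandi and A. Paskin-Cherniavsky,
{\it On the power of correlated randomness in secure computation}, TCC 2013.

\bibitem{ck} I. Csisz\'ar and J. K\"orner, IEEE Trans. Inf. Theory {\bf 24}, 339 (1978).

\bibitem{winter16} A. Winter, Commun. Math. Phys. {\bf 347}, 291 (2016).

\bibitem{gr} L. Gao and C. Rouz\'e, Arch. Ration. Mech. Anal. {\bf 245}, 183 (2022).

\bibitem{winter99} A. Winter, IEEE Trans. Inf. Theory {\bf 45}, 2481 (1999).

\bibitem{amtw} A. Ambainis, M. Mosca, A. Tapp and R. de Wolf, {\it Private quantum channels},
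FOCS 2000.

\bibitem{dlt} D. P. DiVincenzo, D. W. Leung and B. M. Terhal, IEEE Trans. Inf. Theory {\bf 48},
580 (2002).

\end{thebibliography}
\end{document}
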